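# Word maps on PSL₂(ℂ) are surjective, and there are exactly five word images in SL₂(ℂ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nontrivial word map on PSL₂(ℂ) is surjective, and we determine all subsets of SL₂(ℂ) that are images of word maps. Some words take no nontrivial unipotent value on SL₂ over any field. In characteristic 2 they are non-power words that are not surjective on a simple adjoint algebraic group. On PSL₂(ℝ) we construct words with no parabolic values whose elliptic values have arbitrarily small angle.

## 1. Introduction

A word w in the free group F_d defines a map G^d → G on every group G. Write w(G) for its image, and put [x,y] = xyx⁻¹y⁻¹.

Mycielski asked whether every nontrivial word is surjective on PSL₂(ℂ), on PSL₂(ℝ) and on SO(3) [KN, Problem 16.68]. Thom [Th] showed that the answer for SO(3) is no. The survey [GKP2, §2] lists the other two cases as open, even for words that are not proper powers.

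### Previous results

- Borel [Bo] proved that nontrivial word maps on connected semisimple algebraic groups are dominant.
- Bandman and Zarhin [BZ] proved that every nontrivial word attains every element of SL₂(ℂ) of trace ≠ ±2. They also proved surjectivity on PSL₂(ℂ) for words outside the second derived subgroup F_d″.
- Inside F_d″, surjectivity was proved for particular words and families [BZ, GKP1]. These include the double commutators [[xᵏ,yˡ],[xᵐ,yⁿ]], treated by Jezernik and Sánchez [JS], and several words treated by Rani in 2026 [Ra].
- On PSL₂(ℝ), every nontrivial word attains every hyperbolic element [HLS], [GKP2, §2.2].

The usual approach to the complex problem has been to look for a nontrivial unipotent value in SL₂(ℂ). Whether one always exists is a question raised in [GKP1]. We show that it need not exist, but that surjectivity on PSL₂(ℂ) holds anyway.

### Results

For a field K, let 𝒰 = {g ∈ SL₂(K) : tr g = 2, g ≠ I} be the set of nontrivial unipotent elements.

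**Theorem 1.** Let w ≠ 1 have cyclically reduced length n. Let K be an algebraically closed field whose characteristic is 0 or does not divide n. Then w is surjective on PSL₂(K).

Define

P(x,y) = x y x⁻¹ y⁻² x⁻¹ y x,  w₀ = [P(x,y), P(y,x)].

**Theorem 2.** The word w₀ is nontrivial and is not a proper power. For every field K, it takes no value in 𝒰 on SL₂(K). In particular, if char K = 2, it omits every involution of PSL₂(K).

The word w₀ is cyclically reduced of length 32. So for algebraically closed K, it is surjective on PSL₂(K) exactly when char K ≠ 2. It is also non-surjective on PSL₂(2ᵏ) for every k. The first non-power words failing on infinitely many finite simple groups were found in [JLO].

**Theorem 3.** Let K be algebraically closed of characteristic 0. Exactly five subsets of SL₂(K) are images of nontrivial words. Their complements are as follows, where P = P(x,y).

| Complement of the image | A word with this image |
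|---|---|
| ∅ | x |
| −𝒰 | x² |
| {−I} | [x, yx²y⁻¹] |
| 𝒰 | w₀ |
| 𝒰 ∪ {−I} | [P, xP²x⁻²P²x] |

**Theorem 4.**

(a) For every ε ∈ (0,1) there is a nontrivial non-power word in two letters whose values on SL₂(ℝ) all have trace greater than 2 − ε and lie outside 𝒰. On PSL₂(ℝ) it takes no parabolic value, and its elliptic values have rotation angle O(√ε).

(b) Every nontrivial word attains all hyperbolic elements of PSL₂(ℝ) and all elliptic elements of sufficiently small angle.

Part (a) answers, for PSL₂(ℝ), the question in [GKP2, §2.2] on non-surjective non-power words and "almost laws" in noncompact groups. Part (b) shows that one cannot take ε = 0.

Theorem 1 also has consequences in higher rank.

**Corollary 5.** Let G be a simple adjoint group over an algebraically closed field of characteristic 0, and let w ≠ 1.

(a) The image w(G) contains every even unipotent element, and in particular every distinguished or regular one.

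(b) If G has type B_{2k+1}, D_{2k}, E₇, E₈ or G₂, then G ∖ w(G) has codimension at least 2.

### Method and credit

We share some tools with Jambor's L₂-quotient algorithm [Ja]. There one replaces matrices by their traces, uses one polynomial ρ to isolate the reducible pairs, and studies the relation w = ±I through trace polynomials in all characteristics at once. Here we use ρ in §3 and §5, trace coordinates in §5, and matrix identities to separate the condition w = ±I from the weaker condition tr w = ±2.

The root count in Lemma 2.2 is the one behind the Mason–Stothers theorem. The matrix ab − ba is Jørgensen's Lie product, and its action on palindromes is well known (see [GK]).

I also recall an informal announcement on Problem 16.68, which I cannot cite or verify. It gave a word with trace greater than 7/4 on SL₂(ℝ), formed as a commutator of two conjugates of [x,yxy⁻¹]. The shape of the substitution Φ in §5 comes from that recollection. The announcement may also have covered the characteristic 0 case of Theorem 1. I use nothing from it without proof, and I know of no earlier source for Theorems 2, 3 or 4(a).

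### Standard facts

For a, b ∈ SL₂(K), put ρ(a,b) = tr[a,b] − 2. We use the following facts; for (F1)–(F3) see [Ja, §2].

**(F1)** We have tr(ab) + tr(ab⁻¹) = tr a · tr b, and

ρ(a,b) = (tr a)² + (tr b)² − 4 − tr(ab) tr(ab⁻¹).

**(F2)** We have ρ(a,b) = 0 if and only if a and b have a common eigenvector over the algebraic closure of K.

**(F3)** For w ∈ F₂, the trace of w(a,b) is an integer polynomial in the *trace triple* (tr a, tr b, tr ab). Every point of ℂ³ is the trace triple of a pair in SL₂(ℂ).

**(F4)** Non-scalar elements of SL₂(K) with equal traces are conjugate under GL₂(K). Word images are invariant under this conjugation.

**(F5)** Two non-commuting elements of a free group freely generate a free subgroup. A nontrivial commutator in a free group is not a proper power [Sc].

## 2. Proof of Theorem 1

**Lemma 2.1.** Let K be infinite, and let w ∈ F_d have cyclically reduced length n ≥ 1. There are X₁,…,X_d ∈ SL₂(K[t]) such that tr w(X₁,…,X_d) has degree exactly n.

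*Proof.* We may assume that w = z₁⋯zₙ is cyclically reduced. Choose 2d distinct lines L(z) ⊂ K², one for each letter z = xᵢ^{±1}. In a basis whose vectors span L(xᵢ) and L(xᵢ⁻¹), in that order, set

$$X_i=\begin{pmatrix}t&-1\\1&0\end{pmatrix},\qquad X_i^{-1}=\begin{pmatrix}0&1\\-1&t\end{pmatrix}.$$

The matrix assigned to a letter z is linear in t. Its leading coefficient is the projection onto L(z) along L(z⁻¹). Write this projection as e_z φ_z, where the vector e_z spans L(z) and the functional φ_z has kernel L(z⁻¹).

The coefficient of tⁿ in the trace is

$$\prod_{j\in\mathbb Z/n}\varphi_{z_j}(e_{z_{j+1}}).$$

A factor vanishes only if z_{j+1} = z_j⁻¹, which never happens. ∎

**Lemma 2.2.** Let K be algebraically closed with char K ≠ 2. Let W ∈ SL₂(K[t]) and f = tr W, and suppose f′ ≠ 0. Then W(t₀) ∈ 𝒰 ∪ (−𝒰) for some t₀ ∈ K.

*Proof.* Suppose not. For σ = ±1, every root t₀ of f − 2σ then satisfies W(t₀) = σI. So every entry of W − σI is divisible by t − t₀. Since

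det(W − σI) = 2 − σf,

the root t₀ has multiplicity μ ≥ 2. It is therefore a root of f′ of multiplicity at least μ − 1 ≥ μ/2.

The polynomials f − 2 and f + 2 have no common root, and each has deg f roots counted with multiplicity. Hence f′ has at least deg f roots counted with multiplicity. This is impossible, because f′ is nonzero and has smaller degree than f. ∎

*Proof of Theorem 1.* Let W = w(X₁,…,X_d) as in Lemma 2.1, and put f = tr W. The polynomial f takes every value in K. By (F4), w attains every element of SL₂(K) of trace ≠ ±2. It also attains I.

Suppose char K ≠ 2. Since deg f = n is nonzero in K, we have f′ ≠ 0. By Lemma 2.2 and (F4), the image contains all of 𝒰 or all of −𝒰. These two sets have the same image in PSL₂(K), and that image is the only remaining conjugacy class.

Suppose char K = 2. Then n is odd, so some generator has odd exponent sum in w. Send that generator to u ∈ 𝒰 and the others to I. Since u² = I, the value of w is u. ∎

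## 3. Proof of Theorem 2

For a, b ∈ SL₂(K), put J = ab − ba and ρ = ρ(a,b).

**Lemma 3.1.** In every characteristic,

tr J = tr(Ja) = tr(Jb) = 0,  det J = −ρ,  J² = ρI,  Ja = a⁻¹J,  Jb = b⁻¹J.

*Proof.* The three traces vanish by cyclic invariance. Since J = ([a,b] − I)ba, we have det J = 2 − tr[a,b] = −ρ. Cayley–Hamilton then gives J² = ρI.

The adjugate adj X = (tr X)I − X reverses products. Thus

−Ja = adj(Ja) = adj(a) adj(J) = −a⁻¹J.

The same argument applies to b. ∎

Call A ∈ F₂ a *palindrome* if it is unchanged when its letters are written in reverse order. Equivalently, A(x⁻¹,y⁻¹) = A(x,y)⁻¹. By Lemma 3.1, a palindrome satisfies

J·A(a,b) = A(a,b)⁻¹·J.

**Proposition 3.2.** Let A and B be palindromes in the derived subgroup F₂′, and let w = [A,B]. Let K be any field, and let a, b ∈ SL₂(K).

1. If ρ = 0, then w(a,b) = I.
2. If ρ ≠ 0, put M = A(a,b)B(a,b)J and τ = tr M. Then

$$w(a,b)=I+\frac{\tau}{\rho}M,\qquad \operatorname{tr}w(a,b)=2+\frac{\tau^2}{\rho}.\tag{1}$$

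In particular, w(a,b) ∉ 𝒰.

*Proof.* If ρ = 0, then by (F2) we may assume, after extending K, that a and b are upper triangular. Since A, B ∈ F₂′, their values are upper unitriangular, so they commute.

Now let ρ ≠ 0, and write A, B for the values at (a,b). Then

M² = ABJ·ABJ = ABA⁻¹B⁻¹J² = ρ·w(a,b).

Since det M = −ρ, Cayley–Hamilton gives M² = τM + ρI. This proves (1). If tr w(a,b) = 2, then τ = 0, and hence w(a,b) = I. ∎

*Proof of Theorem 2.* The words P(x,y) and P(y,x) are palindromes with zero exponent sum in both letters, so Proposition 3.2 applies. No cancellation occurs when their commutator is written out. Thus w₀ ≠ 1, and w₀ is not a proper power by (F5). In characteristic 2 we have PSL₂(K) = SL₂(K), and 𝒰 is its set of involutions. ∎

## 4. Proof of Theorem 3

Let w ≠ 1. By §2 and (F4), the complement of its image is a union of some of the three sets 𝒰, −𝒰 and {−I}. There are two restrictions:

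- The complement cannot contain both 𝒰 and −𝒰, by Theorem 1.
- It cannot contain both −𝒰 and −I, because the trace −2 is attained.

This leaves the five listed possibilities. We now check the examples. The word x is clear.

**The word x².** It attains 𝒰 and −I. If tr(g²) = −2, then tr g = 0, so g² = −I. Hence it omits exactly −𝒰.

For the other words we use the following observation:

(∗) If [g,h] = −I, then g² = −I.

Indeed, g⁻¹ is then conjugate to −g⁻¹, so tr g = 0.

**The word [x, yx²y⁻¹].** Suppose its value at (a,b) is −I. Then a² = −I by (∗), so the value is I, a contradiction. Thus it omits −I, and therefore attains −𝒰.

Take a = diag(2, 1/2), and let b ≠ I be upper unitriangular. Then ba²b⁻¹ is upper triangular and not diagonal, so its commutator with a lies in 𝒰. Hence the word omits exactly −I.

**The word w₀.** It omits 𝒰 by Theorem 2, so it attains −𝒰 by Theorem 1. It remains to attain −I.

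Choose anticommuting **i**, **j** ∈ SL₂(K) with **i**² = **j**² = −I. Put

a = (I + **i**)/√2,  b = (I + **j**)/√2.

These matrices have determinant 1, and a² = **i**, b² = **j**, a⁻¹**j** = **j**a. Thus a⁻¹b⁻²a⁻¹ = b⁻², and

P(a,b) = ab·b⁻²·ba = a² = **i**.

By symmetry P(b,a) = **j**. Hence w₀(a,b) = [**i**,**j**] = −I.

**The word [P,Q], where Q = xP²x⁻²P²x.** The elements x and P do not commute, so they freely generate a free group. In that group Q is not a power of P, so [P,Q] ≠ 1.

The word Q is a palindrome in F₂′. Hence [P,Q] omits 𝒰 by Proposition 3.2, and attains −𝒰 by Theorem 1.

If its value were −I, then (∗) would give P² = −I. Then Q = I and the value is I, a contradiction. So it omits exactly 𝒰 ∪ {−I}. ∎

## 5. Proof of Theorem 4

By Proposition 3.2, w₀ has trace at least 2 on every real pair with ρ ≥ 0. We construct a substitution whose iterates push every real pair into, or very close to, that region.

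**Lemma 5.1.** If a, b ∈ SL₂(ℝ) and ρ(a,b) < 0, then (tr a)² > 4.

*Proof.* Recall that ρ = −det(ab − ba). Suppose |tr a| ≤ 2. Up to sign and conjugation in GL₂(ℝ), the matrix a is a rotation or is upper unitriangular. For a rotation, ab − ba is symmetric and traceless, so ρ ≥ 0. For an upper unitriangular matrix, ρ = (a₁₂b₂₁)² ≥ 0. ∎

For elements a, b of any group, define

c = bab⁻¹,  k = [a,c],  g = a⁻¹c,  Φ(a,b) = (k, gkg⁻¹).

**Lemma 5.2.** For a, b ∈ SL₂(K), put

T = (tr a)²,  p = ρ(a,b),  q = T − 4 − p,  r = −pq,  B = −pT(q+1)².

Then tr k = r + 2, ρ(k,g) = rB, and

$$\rho(\Phi(a,b))=r^2B\,(B-r-4).\tag{2}$$

*Proof.* Put t = tr(ac⁻¹) = p + 2 and z = tr(ac). By (F1), t + z = T, so z = q + 2. Also tr g = t. Again by (F1),

$$\rho(a,bab^{-1})=2T-4-tz=-pq=p\,(p-T+4).\tag{3}$$

Thus tr k = r + 2.

Apply Lemma 3.1 to the pair (a,c), with J = ac − ca. It gives

k − I = Ja⁻¹c⁻¹ = acJ,

so tr(acJ) = r. It also gives cJc = J, so tr(cacJ) = tr(aJ) = 0.

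Using g = (tr a)c − ac and (ac)² = z·ac − I, we obtain

tr(g·acJ) = (tr a) tr(cacJ) − tr((ac)²J) = −zr.

Hence tr(kg) = t − rz. By (F1), tr(kg⁻¹) = t + rT, and

$$\rho(k,g)=r(r+4)+t^2-(t-rz)(t+rT)=r\,(r+4-t^2+rzT).$$

Now r + 4 − t² = −pT and rzT = −pTq(q+2). Their sum is B, so ρ(k,g) = rB.

Finally, apply (3) to the pair (k,g). This gives ρ(k,gkg⁻¹) = rB(rB − r(r+4)), which is (2). ∎

**Lemma 5.3.** Let a, b ∈ SL₂(ℝ). Put s = −ρ(a,b) and s′ = −ρ(Φ(a,b)), and suppose s′ > 0. Then

0 < s < 1/2 and s′ < 0.99·s,

and the trace triple of Φ(a,b) lies in [0,4]³.

*Proof.* Lemma 5.1, applied to Φ(a,b), shows that r > 0 or r < −4. By (2), B lies strictly between 0 and r + 4.

Suppose r < −4. Then B < 0, so p > 0. Since r = −pq, also q > 0, and hence T > 4. It follows that

B = −pT(q+1)² < −pq < r + 4,

a contradiction.

So r > 0 and 0 < B < r + 4. Thus s = −p > 0. Lemma 5.1 gives T > 4, so q = T − 4 + s > s. We have

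r = sq,  B = sT(q+1)² ≥ 16r.

Together with B < r + 4, this gives r < 4/15 and B < 64/15.

If s ≥ 1/2, then q > 1/2 and

B − r > s(4q² + 7q + 4) > 4,

which is false. Hence s < 1/2, and T = q + 4 − s > q + 7/2. Therefore

$$\frac{B}{sq^2}=T\Bigl(1+\frac1q\Bigr)^2>q+\frac{11}{2}+\frac8q\ge\frac{11}{2}+2\sqrt8>11 .$$

By (2) and r ≤ B/16,

$$\frac{s'}{s}=sq^2\,B\,(r+4-B)<\frac1{11}B^2\Bigl(4-\frac{15}{16}B\Bigr)\le\frac1{11}\cdot\frac43\Bigl(\frac{128}{45}\Bigr)^2<0.99 .$$

Here we used that the cubic has its maximum on B > 0 at B = 128/45.

For the last assertion, put k′ = gkg⁻¹. Then

tr k = tr k′ = 2 + r,  tr(kk′) = (2+r)² − (2+rB) = 2 + r(r + 4 − B).

Since 0 < r < 4/15 and 0 < r + 4 − B < 4, all three traces lie in [0,4]. ∎

*Proof of Theorem 4(a).* Define words by (uₙ,vₙ) = Φⁿ(x,y), and put wₙ = w₀(uₙ,vₙ) for n ≥ 1.

The right side of (2) is nonzero for

$$a=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\2&1\end{pmatrix},$$

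where r = 16 and B = −144. So u₁ and v₁ do not commute. By (F5), Φ defines an injective endomorphism of F₂. Each wₙ is therefore a nontrivial commutator, and so is not a proper power. Every value of wₙ is a value of w₀, so none lies in 𝒰.

By (F3), tr w₀ − 2 is a polynomial H in the trace triple. By Proposition 3.2, H vanishes wherever ρ does. By compactness there is δ > 0 such that |H| < ε at all points of [0,4]³ where |ρ| < δ. Choose n ≥ 1 with 0.99ⁿ/2 < δ.

Let a, b ∈ SL₂(ℝ), and put ρ_j = ρ(Φʲ(a,b)). There are two cases.

- If ρₙ ≥ 0, then tr wₙ(a,b) ≥ 2 by Proposition 3.2.
- If ρₙ < 0, apply Lemma 5.3 repeatedly. All of ρ₀,…,ρₙ are negative, |ρₙ| < 0.99ⁿ/2 < δ, and the trace triple of Φⁿ(a,b) lies in [0,4]³. Hence tr wₙ(a,b) > 2 − ε.

The trace bound also excludes −𝒰, so wₙ has no parabolic value on PSL₂(ℝ). ∎

*Proof of Theorem 4(b).* Since SL₂(ℝ) is connected, the traces of the values of w form an interval containing 2. This interval is unbounded by Lemma 2.1. By (F4), w attains every hyperbolic element of PSL₂(ℝ). For the elliptic elements, it suffices to find one value of trace less than 2.

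Embedding F_d in F₂ replaces w by a nontrivial word whose image is contained in that of w. So assume d = 2. Consider complex pairs

$$a=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix},\qquad b=\begin{pmatrix}\alpha&\beta\\\gamma&(1+t)/\alpha\end{pmatrix},\qquad t=\beta\gamma .$$

The function tr w(a,b) is invariant under diagonal conjugation, so it lies in ℤ[λ^{±1}, α^{±1}, t]. The conjugates of these pairs are Zariski dense in SL₂(ℂ)², so it is nonconstant by Lemma 2.1. Write

tr w(a,b) − 2 = tᵐ E(λ,α,t),  with E(λ,α,0) ≢ 0.

If m is odd, choose nonzero real λ, α with E(λ,α,0) ≠ 0. A small real t of the appropriate sign gives trace less than 2.

If m is even, choose λ, α₀ of modulus 1 with E(λ,α₀,0) ≠ 0. For small real t, put

α = α₀√(1+t),  β = √|t|,  γ = sgn(t)√|t|.

The pair lies in SU(2) for t < 0 and in SU(1,1) for t > 0. Along this path E is continuous, real and nonzero, so it has constant sign. That sign is negative, because traces in SU(2) are at most 2.

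Thus w has a value of trace less than 2 on SU(1,1). This group is conjugate to SL₂(ℝ) in GL₂(ℂ). ∎

## 6. Proof of Corollary 5

We use standard structure theory, for which see [Ca].

**(a)** By the Jacobson–Morozov theorem, a unipotent element u ≠ 1 is the image of an element of 𝒰 under a homomorphism φ: SL₂ → G. To say that u is even means that all weights of SL₂ on Lie(G) are even. This holds for distinguished elements [Ca, Ch. 5].

In that case φ(−I) acts trivially on Lie(G), so φ(−I) = 1 because G is adjoint. Thus φ factors through PSL₂, and Theorem 1 applies.

**(b)** Let S be a maximal torus, of dimension ℓ. In each listed type there is a set of ℓ pairwise strongly orthogonal roots in which every root length occurs. By Weyl conjugacy, every root belongs to such a set α₁,…,α_ℓ. The set defines a homomorphism ψ: (SL₂)^ℓ → G whose image contains S. If s = ∏ αᵢ^∨(tᵢ), then αᵢ(s) = tᵢ².

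If s is regular, then every tᵢ ≠ ±1. Each coordinate diag(tᵢ,tᵢ⁻¹) is then a value of w, and so is s. This case is due to Gordeev, Kunyavskiĭ and Plotkin.

Next let su be a Jordan decomposition with s ∈ S and u ≠ 1. Suppose that ±α₁ are the only roots trivial on s. Then u = ψ(U,I,…,I) for some U ∈ 𝒰.

Since G is adjoint, α₁ belongs to a basis of the character lattice. So ker α₁ is connected, and it equals the subtorus generated by α₂^∨,…,α_ℓ^∨. By Theorem 1, choose σ = ±1 such that σU is a value of w on SL₂. Both s and α₁^∨(σ) lie in ker α₁, so

s = α₁^∨(σ) ∏_{i>1} αᵢ^∨(tᵢ),  with tᵢ² = αᵢ(s) ≠ 1.

Thus su is the image under ψ of the tuple with coordinates σU and diag(tᵢ,tᵢ⁻¹) for i > 1. Each coordinate is a value of w, so su ∈ w(G).

Two kinds of elements remain:

- Semisimple elements on which exactly one pair of roots is trivial. They form a set of dimension (ℓ − 1) + (dim G − ℓ − 2) = dim G − 3.
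- Elements whose semisimple part is killed by two linearly independent roots. Up to conjugacy, these semisimple parts lie in a subset of S of dimension at most ℓ − 2. The elements whose semisimple part lies in a given class form a set of dimension dim G − ℓ. So the total dimension is at most dim G − 2. ∎

We do not settle full surjectivity on adjoint groups of rank at least 2. Nor do we settle the case of PSL₂ in odd characteristic dividing the length of the word.

## References

[BZ] T. Bandman, Yu. G. Zarhin, *Surjectivity of certain word maps on PSL(2,ℂ) and SL(2,ℂ)*, Eur. J. Math. 2 (2016); arXiv:1407.3447.

[Bo] A. Borel, *On free subgroups of semi-simple groups*, Enseign. Math. 29 (1983).

[Ca] R. W. Carter, *Finite Groups of Lie Type: Conjugacy Classes and Complex Characters*, Wiley, 1985.

[GK] J. Gilman, L. Keen, *Discreteness criteria and the hyperbolic geometry of palindromes*, Conform. Geom. Dyn. 13 (2009).

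[GKP1] N. Gordeev, B. Kunyavskiĭ, E. Plotkin, *Word maps, word maps with constants and representation varieties of one-relator groups*, J. Algebra 500 (2018); arXiv:1801.00379.

[GKP2] N. Gordeev, B. Kunyavskiĭ, E. Plotkin, *Geometry of word equations in simple algebraic groups over special fields*, Russian Math. Surveys 73 (2018); arXiv:1808.02303.

[HLS] C. Y. Hui, M. Larsen, A. Shalev, *The Waring problem for Lie groups and Chevalley groups*, Israel J. Math. 210 (2015).

[Ja] S. Jambor, *An L₂-quotient algorithm for finitely presented groups on arbitrarily many generators*, arXiv preprint, 2014.

[JLO] S. Jambor, M. W. Liebeck, E. A. O'Brien, *Some word maps that are non-surjective on infinitely many finite simple groups*, Bull. London Math. Soc. 45 (2013).

[JS] U. Jezernik, J. Sánchez, *On surjectivity of word maps on PSL₂*, J. Algebra 587 (2021); arXiv:2101.12534.

[KN] E. I. Khukhro, V. D. Mazurov (eds.), *Unsolved Problems in Group Theory: The Kourovka Notebook*.

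[Ra] S. Rani, *Surjectivity of certain word maps on SU(2) and SL(2,ℂ)*, arXiv:2605.28039.

[Sc] M.-P. Schützenberger, *Sur l'équation a^{2+n} = b^{2+m}c^{2+p} dans un groupe libre*, C. R. Acad. Sci. Paris 248 (1959).

[Th] A. Thom, *Convergent sequences in discrete groups*, Canad. Math. Bull. 56 (2013).
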